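\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}

\begin{document}

\title[The Cartwright-Littlewood-Bell theorem for oriented maps]{The Cartwright-Littlewood-Bell theorem for branched coverings and all oriented maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a branched covering of the plane, of any degree and either orientation, has a fixed point in every invariant acyclic continuum. The same is true of all compositions of open and monotone perfect surjections of the plane, and of light open maps defined only near the continuum. This was known for maps of positive degree and for homeomorphisms. The case of negative degree was left open by Blokh and Oversteegen, already in degree $-2$. Our argument also gives a new proof of Bell's theorem on orientation reversing homeomorphisms.
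\end{abstract}

\maketitle

\section{Introduction}

The plane fixed point problem, Problem 107 of the Scottish Book \cite{Ma}, asks whether every map of an acyclic plane continuum into itself has a fixed point. Here a \emph{continuum} is a nonempty compact connected set, it is \emph{acyclic} if its complement in the plane is connected, and a set $C$ is \emph{invariant} under $f$ if $f(C)\subseteq C$. The classical partial answer is due to M.~L. Cartwright and J.~E. Littlewood when orientation is preserved, and to H.~Bell when it is reversed.

\medskip\noindent
{\bfseries Theorem A.} {\itshape (Cartwright \& Littlewood \cite{CL}, Bell \cite{Be2}) A homeomorphism of the plane has a fixed point in every invariant acyclic continuum.}
\medskip

The orientation preserving half has a very short proof, found by M.~Brown \cite{Br}. J.~P. Boro\'nski \cite{Bo} adapted it to non-invariant continua, and the question that ends his paper was answered by P.~Kucharski \cite{Kc}. These arguments rest on Brouwer's theorem that a bounded orbit forces a fixed point. That theorem fails when orientation is reversed \cite{By}, and so does the corresponding statement for non-invariant continua \cite{Bo}.

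The same asymmetry appears when one moves towards the plane fixed point problem by giving up injectivity. Bell announced a version of Theorem A for holomorphic maps, and V.~Akis \cite{Ak} treated smooth maps with non-negative Jacobian and isolated singularities. Blokh, Fokkink, Mayer, Oversteegen and Tymchatyn then introduced the class of \emph{oriented maps}. These are the compositions of open and monotone perfect surjections of the plane, so they include all branched coverings. An oriented map is \emph{positively} or \emph{negatively oriented} according to the sign of its degree. Write $T(C)$ for the union of $C$ and its bounded complementary domains.

\medskip\noindent
{\bfseries Theorem B.} {\itshape (\cite[Theorem 7.1.3]{BFMOT}) If $f$ is positively oriented and $C$ is a continuum with $f(C)\subseteq T(C)$, then $f$ has a fixed point in $T(C)$.}
\medskip

For negatively oriented $f$ this gives only a fixed point of $f^2$. A.~Blokh and L.~Oversteegen singled out the negatively oriented case as the main remaining question for branched coverings. In degree $-2$ they described what a counterexample would have to look like (see also \cite{GS} for two-fold branched coverings).

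\medskip\noindent
{\bfseries Theorem C.} {\itshape (Blokh \& Oversteegen \cite{BO}) Suppose a branched covering of the plane of degree $-2$ has no fixed point in an invariant acyclic continuum $C$. Then $C$ contains a fully invariant indecomposable continuum with exactly three fixed prime ends, one an outchannel and the other two inchannels.}
\medskip

We show that there is no counterexample, in this or any other degree.

\begin{theorem}\label{main1}
Let $f:\C\to\C$ be an oriented map and let $C$ be a continuum with $f(C)\subseteq T(C)$. Then $f$ has a fixed point in $T(C)$. In particular, every branched covering of the plane has a fixed point in every invariant acyclic continuum.
\end{theorem}

A map is \emph{light} if its point preimages are totally disconnected. For light maps no global hypothesis is needed.

\begin{theorem}\label{main2}
Let $C$ be an acyclic plane continuum, $N$ an open neighborhood of $C$, and $f:N\to\C$ a light open map with $f(C)\subseteq C$. Then $f$ has a fixed point in $C$.
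\end{theorem}

\begin{corollary}\label{main3}
Let $f$ map an acyclic plane continuum $C$ into itself. Then $f$ has a fixed point in $C$, provided that on a neighborhood of $C$ either
\begin{enumerate}
\item $f$ is antiholomorphic, or
\item $f$ is of class $C^1$ and its Jacobian has only isolated zeros.
\end{enumerate}
\end{corollary}

The plane fixed point problem for arbitrary continuous maps is not settled here. Our results show that a counterexample cannot extend to a light open map on any neighborhood of the continuum.

Theorem B is proved by showing that a fixed point index is positive. In negative degree the index may vanish (Example \ref{index}), and we argue differently. A minimal counterexample has exactly one outchannel, and it accumulates on the whole boundary. This goes back to Bell \cite{Be1}, Sieklucki \cite{Si} and Iliadis \cite{Il}, with uniqueness proved in \cite{BFMOT}; we include short proofs of the forms we need. Inchannels, and the use of an invariant path in the outchannel, come from \cite{BO}. Our first new step is to build from that path a \emph{trap} which forward iterates of suitable continua cannot leave (Claim \ref{trap}). It excludes inchannels, and with them the configuration in Theorem C. In general, however, we cannot assume that the continuum is fully invariant, so $f$ need not act on its circle of prime ends. The second new step is a count of lifted rays (Claim \ref{gaps}), which controls the places where this action is undefined and allows us to set the trap there too.

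\section{Preliminaries}

A map is \emph{perfect} if preimages of compact sets are compact, and \emph{monotone} if point preimages are connected. Branched coverings are assumed to have finite degree. By \cite[Section 3.7]{BFMOT}, the oriented maps are exactly the maps $f=g\circ h$, where $h:\C\to\C$ is a monotone perfect surjection and $g:\C\to\C$ is a branched covering. Preimages of connected sets under $h$ are connected, so its point preimages are acyclic continua. This property of $h$, and the openness of $g$, give
\begin{equation}\label{hull}
f(T(K))\subseteq T(f(K))\quad\text{for every continuum }K.
\end{equation}

We shall use two classical theorems. The first is the \emph{approximation theorem} \cite{Yo,Sb}: if $h:V\to V'$ is a perfect surjection between open plane sets whose point preimages are acyclic continua, and $\varepsilon:V\to(0,\infty)$ is continuous, then there is a homeomorphism $h_1:V\to V'$ with $|h_1-h|<\varepsilon$. The second is \emph{Browder's theorem} \cite{Bd}: if $D$ is a closed disk and $H:D\times[a,b]\to D$ is continuous, then $\{(z,r):H(z,r)=z\}$ contains a continuum meeting both $D\times\{a\}$ and $D\times\{b\}$. The next two lemmas are standard as well.

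\begin{lemma}\label{sep}
Let $L_1,\dots,L_4$ be disjoint topological rays tending to $\infty$, in this cyclic order at $\infty$. If a closed connected set $K\subseteq\C$ contains unbounded subrays of $L_1$ and $L_3$, then $K$ meets every connected set containing $L_2\cup L_4$.
\end{lemma}
\begin{proof}
Otherwise $L_2$ and $L_4$ are joined by an arc in the open set $\C\sm K$. This gives a Jordan curve through $\infty$ which misses $K$ and separates the two subrays.
\end{proof}

\begin{lemma}\label{jan}
Let $F,F'$ be disjoint finite subsets of an acyclic plane continuum $K$. If two points are joined by a continuum in $K\sm F$ and by a continuum in $K\sm F'$, then they are joined by a continuum in $K\sm(F\cup F')$.
\end{lemma}
\begin{proof}
Remove from $K$ small disjoint open neighborhoods of $F$ and of $F'$, to obtain compact sets $B$ and $B'$ with union $K$, each containing the corresponding continuum. As $\check H^1(K;\Z)=0$, the Mayer--Vietoris sequence shows that every continuous function $B\cap B'\to\Z$ is a difference of such functions on $B$ and on $B'$. It therefore takes the same value at the two points, so they lie in one component of $B\cap B'$.
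\end{proof}

Let $M$ be a nondegenerate acyclic continuum and $U=\C\sm M$. Take a conformal map from the exterior of the unit disk onto $U$, fixing $\infty$, and let $\varphi(\theta,r)$ be the image of $e^{2\pi(r+i\theta)}$, for $r>0$. In these coordinates $U$ is compactified to a closed disk $\hat U$, with center $\infty$ and boundary $\R/\Z$. The \emph{external ray} of angle $\theta$ is $R_\theta=\varphi(\{\theta\}\times(0,\infty))$, and its limit set $\Pi_\theta=\ol{R_\theta}\sm R_\theta$ is a continuum in $\partial M$. If $\Pi_\theta=\{z_\theta\}$, the ray \emph{lands} at $z_\theta$. Almost every ray lands, and the angles of the rays landing at a given point form a null set \cite{Po}. Fix a set of full measure of angles whose rays land, and call these angles \emph{regular}.

\begin{lemma}\label{short}
Let $\varepsilon>0$. For all sufficiently small $\rho>0$, every segment of length at most $4\rho$ in $\R\times[\rho,1]$ has $\varphi$-image shorter than $\varepsilon$, and every interval of length $\rho$ contains a regular $\theta$ for which $\varphi(\{\theta\}\times(0,\rho])$ is shorter than $\varepsilon$.
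\end{lemma}
\begin{proof}
By Koebe's theorem $r|D\varphi(\theta,r)|\to0$ uniformly as $r\to0$, which gives the first assertion. By the Cauchy--Schwarz inequality, the mean length in the second assertion is at most the square root of the area of $\varphi(\R\times(0,\rho])$. This area tends to $0$.
\end{proof}

Moving along these short paths we obtain the following three facts.

\begin{itemize}
\item[(R1)] For every $\theta$ there are regular $\theta_n\to\theta$, approaching strictly from a prescribed side, such that all limit points of the sets $\ol{R_{\theta_n}}$ lie in $\ol{R_\theta}$.
\item[(R2)] If $\alpha<\beta$, $\theta_n\in[\alpha,\beta]$ and $r_n\to0$, then every limit point of $\varphi(\theta_n,r_n)$ is a limit of points $z_\theta$ with $\theta\in(\alpha,\beta)$ regular.
\item[(R3)] Let $\rho_i=2^{-i}$. For every $\theta$ there are regular $\alpha_i\in(\theta-2\rho_i,\theta-\rho_i)$ and $\beta_i\in(\theta+\rho_i,\theta+2\rho_i)$ with the following property. For large $i$ put
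\begin{gather*}
S_i=\varphi\big((\alpha_i,\beta_i)\times(0,\rho_i)\big),\qquad Q_i=U\cap\partial S_i,\\
N_i=Q_{i-1}\cup Q_i\cup Q_{i+1}\cup\varphi\big(\{\theta\}\times[\rho_{i+1},\rho_{i-1}]\big).
\end{gather*}
Then $\operatorname{diam}N_i\to0$, and the set of limit points of the open arcs $Q_i$ is $\Pi_\theta$.
\end{itemize}

We call the $S_i$ \emph{boxes} at $\theta$, and the $Q_i$ their \emph{crosscuts}. An unbounded connected subset of $U$ which accumulates in $\hat U$ at $\theta$ meets every $Q_i$. Hence its closure in the plane contains $\Pi_\theta$.

\section{Proofs of the main results}

Suppose that Theorem \ref{main1} fails for $f=g\circ h$. By Theorem B the degree of $f$ is negative. By \eqref{hull} and Zorn's lemma, $T(C)$ contains a minimal invariant acyclic continuum $M$. It has no fixed point, so it is nondegenerate. Put $Z=\partial M$ and $U=\C\sm M$. If $K\subseteq M$ is an invariant continuum, then $T(K)=M$ by \eqref{hull}. Thus
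\begin{equation}\label{min}
\text{every invariant continuum in $M$ contains $Z$.}
\end{equation}

We first simplify $f$ without changing it on $M$. Let $D_r$ be the closed disk $M\cup\varphi(\R\times(0,r])$. Choose $r$ so that $D_r\sm M$ contains no critical value of $g$. The component $D'$ of $g^{-1}(D_r)$ containing $h(M)$ is a closed disk. The part of $D'$ over $D_r\sm M$ is a single annulus, since each of its components has a boundary circle over $\partial D_r$. Redefine $g$ outside $D'$ as a covering of $\C\sm D_r$. Then
\[
M'=h(M),\qquad X'=g^{-1}(M),\qquad X=h^{-1}(X')=f^{-1}(M)
\]
are continua, $X'$ and $X$ are acyclic, $M'\subseteq X'$ and $M\subseteq X$. Next apply the approximation theorem, with $\varepsilon(z)=\min\{1,\operatorname{dist}(z,X)\}$, to make $h$ a homeomorphism of $\C\sm X$ onto $\C\sm X'$.

Now $f:\C\sm X\to U$ is an orientation reversing covering, with $d\geq1$ sheets, say. So $\C\sm X$ has coordinates $\psi(t,r)$, periodic in $t$ with period $d$, such that
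\[
f(\psi(t,r))=\varphi(-t,r).
\]
Let $L_t=\psi(\{t\}\times(0,\infty))$ and $L'_t=h(L_t)$, and let $\Pi'_t\subseteq X'$ be the limit set of $L'_t$. We call $t$ the \emph{index} of these rays. Note that $g(\Pi'_t)=\Pi_{-t}$, and that near $\infty$ both $L_t$ and $R_\theta$ turn counterclockwise as their parameters increase. Let $b(t)\in[0,1)$ be the fractional part of $-t$.

As regular angles we take those whose rays land at a point that is not a critical value of $g$. An index $t$ is \emph{regular} if the angle $-t$ is. In that case $L'_t$ lands at a point $z'_t$, and $z'_t,z'_{t+1},\dots,z'_{t+d-1}$ are the $d$ distinct $g$-preimages of $z_{-t}$. For regular $t$ put
\[
\Phi_t=h^{-1}(z'_t),\qquad E_t=L_t\cup\Phi_t=h^{-1}(\ol{L'_t}).
\]
The set $E_t$ is closed and connected. Since $g$ is perfect and finite-to-one, a connected set near $X'$ with small $g$-image is itself small. Lifting the paths of Lemma \ref{short}, we see that (R1) and (R2) also hold for the rays $L'_t$, with $h\circ\psi$ in place of $\varphi$. Finally, fix $r_0$ such that $f$ has no fixed point in $D=D_{r_0}$.

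\subsection*{A dense ray and its lifts}

\begin{claim}\label{dense}
After a shift of the angular coordinates, $\Pi_0=Z=f(Z)$ and $h(Z)\subseteq\Pi'_0$. Moreover, if $S_i$ are boxes at $0$, then
\begin{enumerate}
\item there are $t_n\to0$ and $r_n\to0$ such that $\psi(t_n,r_n)$ tends to $0$ in $\hat U$;
\item for large $i$ there is $w_i\in Q_i$ with $f(w_i)\in U\sm S_i$.
\end{enumerate}
\end{claim}
\begin{proof}
Call $z=\varphi(\theta,r)$ an \emph{exit point} if $f(z)=\varphi(\theta,r')$ with $r'>r$. Let $\pi_r:\C\to D_r$ be the retraction along external rays. For $r\le r_0$, each fixed point of $\pi_r\circ f$ is an exit point on $\partial D_r$. By Browder's theorem there is a continuum $C_n$ of exit points joining $\partial D$ to a point $p_n\in\partial D_{1/n}$. Write $p_n=\psi(t_n,r_n)=\varphi(-t_n,1/n)$. Then $r_n\to0$, because $f(M)\subseteq M$. Pass to a subsequence and shift $t$ and $\theta$ by opposite constants, so that $t_n\to0$. This gives (1).

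Fix a large $i$, and take $n$ with $-t_n\in(\alpha_i,\beta_i)$ and $p_n\in S_i$. The component of $C_n\cap(S_i\cup Q_i)$ containing $p_n$ meets $Q_i$ at some point $w_i$. Each point of this component has the form $\psi(j-\theta,r)$ with $\theta\in[\alpha_i,\beta_i]$ and $j\in\Z$, and $j$ is locally constant modulo $d$. Hence $w_i=\psi(-\theta,r)$ for some $\theta\in[\alpha_i,\beta_i]$. As $Q_i$ is small, $f(w_i)\notin Q_i$, and since $w_i$ is an exit point it follows that $r>\rho_i$. This gives (2). By Lemma \ref{short} it also gives $\operatorname{dist}(h(w_i),L'_0)\to0$.

Every $z\in\Pi_0$ is a limit point of the $w_i$, so $h(z)\in\Pi'_0$ and $f(z)\in\Pi_0$. By \eqref{min}, first $\Pi_0=Z$ and then $f(Z)=Z$.
\end{proof}

It follows that \emph{no two external rays land at the same point}. For suppose $R_\alpha$ and $R_\beta$ do, where $0<\alpha<\beta<1$. Some $R_\sigma$ with $\alpha<\sigma<\beta$ lands elsewhere. The connected set $R_0\cup\ol{R_\sigma}$ then misses $\ol{R_\alpha}\cup\ol{R_\beta}$, contrary to Lemma \ref{sep}. Consequently the sets $E_t$ are disjoint for indices that differ modulo $d$. Let
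\[
A=\{t\text{ regular}: z'_t\in M'\}=\{t\text{ regular}:\Phi_t\cap M\neq\emptyset\}.
\]
Since $f(Z)=Z$, every regular index is congruent modulo $1$ to an element of $A$. The components of $\R\sm\ol A$ will be called \emph{gaps}.

Let $t$ be regular. As $z_{-t}\in\Pi_0$ and $g$ is a local homeomorphism at $z'_t$, we have $z'_t\in\Pi'_j$ for some $j\in\Z$. Furthermore,
\begin{equation}\label{arc}
\begin{gathered}
\text{if $t\notin A$, $j\in\Z$ and $z'_t\in\Pi'_j$, then $A$ misses one of}\\
\text{the two open arcs of $\R/d\Z$ between $t$ and $j$.}
\end{gathered}
\end{equation}
Indeed, if $s,u\in A$ lay in different arcs, the disjoint connected sets $M'\cup L'_s\cup L'_u$ and $\ol{L'_t}\cup L'_j$ would contradict Lemma \ref{sep}.

So every regular index outside $A$ lies in the closure of a gap, and the closure of every gap contains an integer. In particular there are only finitely many gaps modulo $d$. From now on we declare all indices congruent modulo $1$ to endpoints of gaps, and the corresponding angles, not to be regular. This deletes the isolated points of $\ol A$, and keeps \eqref{arc} valid. Now \emph{$\ol A$ is a locally finite union of disjoint nondegenerate closed intervals whose endpoints are not regular, and $A$ consists of all regular indices in $\ol A$}.

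For $t_0\le t_1$ let $Y(t_0,t_1)\subseteq X'$ be the continuum of all limits of points $h(\psi(t,r))$ with $t\in[t_0,t_1]$ and $r\to0$. Its $g$-image lies in $Z$.

\begin{claim}\label{gaps}
Let $(t_0,t_1)$ be a gap and $Y=Y(t_0,t_1)$. Then
\begin{enumerate}
\item $\Pi'_{t_0}\cup\Pi'_{t_1}\subseteq Y\cap M'$ and $g(Y\cap M')\neq Z$;
\item $0<b(t_0)\le b(t_1)$;
\item $z_\theta\notin g(Y\cap M')$ for every regular $\theta\in(0,1)\sm[b(t_0),b(t_1)]$.
\end{enumerate}
\end{claim}
\begin{proof}
By (R2), applied to the adjacent intervals of $\ol A$, both $\Pi'_{t_0}$ and $\Pi'_{t_1}$ lie in $M'$. Let $J=\Z\cap(t_0,t_1)$, and let $m$ be its cardinality. If $t\in(t_0,t_1)$ is regular then $z'_t\notin M'$, so by \eqref{arc} every integer $j$ with $z'_t\in\Pi'_j$ belongs to $J$ modulo $d$. By (R2) these points $z'_t$ are dense in $Y$. Hence $Y=\bigcup_{j\in J}\Pi'_j$.

For regular $\theta\in(0,1)$ let $n(\theta)$ be the number of $t\in(t_0,t_1)$ with $b(t)=\theta$. Take any sequence $r_k\to0$ with $\varphi(0,r_k)\to z_\theta$. Along a subsequence, the $d$ points $h(\psi(j,r_k))$, $j\in\Z/d\Z$, converge to the $d$ distinct points of $g^{-1}(z_\theta)$. The $n(\theta)$ points $z'_t$ with $t$ in the gap can only be obtained from indices $j\in J$. So $n(\theta)\le m$. If $n(\theta)=m$, these points use up all of $J$. Every point of $Y\cap g^{-1}(z_\theta)$ is obtained from such a sequence and some $j\in J$, so in that case $z_\theta\notin g(Y\cap M')$.

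For $\theta$ close to $0$ we have $n(\theta)\geq m$, which proves (1). Thus $\Pi_{-t_0}$ and $\Pi_{-t_1}$ differ from $Z$, and $t_0,t_1\notin\Z$. As $t$ crosses the gap, $b(t)$ decreases from $b(t_0)$ to $0$, makes $m-1$ full turns, and then decreases from $1$ to $b(t_1)$. Therefore
\[
n(\theta)=m-1+\mathbf 1_{\{\theta<b(t_0)\}}+\mathbf 1_{\{\theta>b(t_1)\}}.
\]
The inequality $n(\theta)\le m$ gives (2), and the case of equality gives (3).
\end{proof}

Since $g(\Pi'_0\cap M')=Z$ by Claim \ref{dense}, part (1) shows that $0$ is an interior point of $\ol A$.

\subsection*{Channels}

Let $t$ be an interior point of $\ol A$, and let $S_i$ be boxes at $\theta=-t$. For $\sigma$ near $\theta$ define an inverse branch of $f$ by $G(\varphi(\sigma,r))=\psi(-\sigma,r)$. Consider the continuum
\[
\tilde Q_i=G(Q_i)\cup\Phi_{-\alpha_i}\cup\Phi_{-\beta_i},
\]
which $f$ maps onto $\ol{Q_i}$. For large $i$ both $\Phi_{-\alpha_i}$ and $\Phi_{-\beta_i}$ meet $M$. Let $\Omega_i$ be the component of $U\sm\tilde Q_i$ containing $G(S_i)$. We call $t$ a \emph{channel} if $\Pi_\theta=Z$ and, for all large $i$, the set $\Omega_i$ meets every box $S_j$.

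\begin{claim}\label{channel}
Every channel is of one of the following two kinds:
\begin{itemize}
\item an \emph{outchannel}: $G(S_i\cup Q_i)\subseteq S_{i+1}$ for all large $i$;
\item an \emph{inchannel}: $f(S_i\cup Q_i)\subseteq M\cup S_{i+1}$ for all large $i$.
\end{itemize}
The index $0$ is an outchannel.
\end{claim}
\begin{proof}
The unbounded connected set $O_i=\C\sm(X\cup G(S_i))$ misses $\Omega_i$. Otherwise $\Omega_i$ would contain $O_i\sm G(Q_i)$, and there would be a closed curve in $U$ meeting $\tilde Q_i$ only once, at a point where it crosses $G(Q_i)$. Its winding numbers about $\Phi_{-\alpha_i}$ and $\Phi_{-\beta_i}$ would differ. This is impossible, as both sets meet the continuum $M$.

For large $i$ the small connected set $N_i$ satisfies $f(\ol{N_i})\cap\ol{N_i}=\emptyset$, so it misses $\tilde Q_i$. There are two possibilities.

(a) $N_i\cap\Omega_i=\emptyset$. Then $\Omega_i$ misses $Q_{i+1}$ and meets $S_{i+1}$, so $\Omega_i\subseteq S_{i+1}$. As $G(Q_i)$ also misses $Q_{i+1}$, we get $G(S_i\cup Q_i)\subseteq S_{i+1}$.

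(b) $N_i\subseteq\Omega_i$. Then $O_i$ misses $Q_{i-1}$, and hence also $S_{i-1}$. So $f(S_{i-1}\cup Q_{i-1})\subseteq M\cup S_i$.

If (a) held for $i$ and (b) for $i+1$, we would have $Q_i=f(G(Q_i))\subseteq M\cup S_{i+1}$, which is false. Thus the same alternative holds for all large $i$. The index $0$ is a channel by Claim \ref{dense}(1), and it is not an inchannel by Claim \ref{dense}(2).
\end{proof}

For an outchannel $t=-\theta$ and any large $i$ there is an injective path $\gamma:[0,\infty)\to U$ such that
\begin{equation}\label{gamma}
\begin{gathered}
\gamma(0)=\varphi(\theta,\rho_i),\qquad \gamma((0,\infty))\subseteq S_i,\\
f(\gamma(v+1))=\gamma(v)\ \text{ for }v\ge0,\qquad Z\subseteq\ol{\gamma([0,\infty))}.
\end{gathered}
\end{equation}
To construct it, start at $\gamma(1)=G(\gamma(0))\in S_{i+1}$. Follow $L_t$ outwards until it first meets $Q_{i+1}$, and continue to $\gamma(0)$ by an arc through $S_i\sm(S_{i+1}\cup Q_{i+1})$. This defines $\gamma$ on $[0,1]$, and we put $\gamma(v+1)=G(\gamma(v))$. With $B=S_i\cup Q_i$ we have $\gamma([n,n+1))\subseteq G^n(B)\sm G^{n+1}(B)$, so $\gamma$ is injective. Also $G^n(B)\subseteq S_{i+n}$ for $n\ge1$, so $\gamma$ meets every $Q_j$ with $j\ge i$, and accumulates on $\Pi_\theta=Z$.

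\begin{claim}\label{unique}
Every outchannel is an integer.
\end{claim}
\begin{proof}
Suppose there are outchannels at two angles which differ modulo $1$, and choose regular angles $\sigma_1,\sigma_2$ separating them on $\R/\Z$. Take a large round circle about the origin, surrounding $D$, which each ray $R_\sigma$ crosses at a single point $e_\sigma$. Let $\Theta$ be a continuous argument of $z-f(z)$ on $D$. For $\sigma\in\{\sigma_1,\sigma_2\}$, continue the argument of $z-f(z_\sigma)$ along $\ol{R_\sigma}$, starting with the value $\Theta(z_\sigma)$ at $z_\sigma$. Let $c_\sigma$ be its value at $e_\sigma$.

Let $\theta$ be the angle of either outchannel, and take $\gamma$ as in \eqref{gamma}, contained in $D$ and disjoint from $R_{\sigma_1}\cup R_{\sigma_2}$. For large $k$ form an arc as follows. Go from $e_\theta$ along $R_\theta$ to $\gamma(0)$, and then along $\gamma$ to its first point $\gamma(v_k)$ at distance $1/k$ from $z_\sigma$. Go straight towards $z_\sigma$ until $\ol{R_\sigma}$ is reached, and then along $\ol{R_\sigma}$ to $e_\sigma$.

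For $w$ preceding $z$ on this arc, let $\Psi(z,w)$ be the continuous argument of $z-w$ normalized by $\Psi(\gamma(1),\gamma(0))=\Theta(\gamma(1))$. By continuity $\Psi(\gamma(v),\gamma(v-1))=\Theta(\gamma(v))$ for $1\le v\le v_k$. Since $\gamma(v_k-1)\to f(z_\sigma)\notin\ol{R_\sigma}$, it follows that
\[
\Psi(e_\sigma,\gamma(v_k-1))\to c_\sigma\quad\text{as }k\to\infty.
\]

The arc lies inside the circle, apart from its ends. So there is an argument $\omega$ of $e_\theta$ with $|\Psi(z,e_\theta)-\omega-\pi|<\pi/2$ for all $z$. Taking $z=\gamma(1)$ shows that $\omega$ does not depend on $\sigma$ or $k$. Let $\omega_\sigma$ be the argument of $e_\sigma$ in $(\omega,\omega+2\pi)$. Then $\Psi(e_\sigma,e_\theta)=(\omega+\omega_\sigma+\pi)/2$, which is within $\pi/2$ of $\omega_\sigma$. As $w$ moves inside the circle, $\Psi(e_\sigma,w)$ stays within $\pi/2$ of $\omega_\sigma$. Hence $|c_\sigma-\omega_\sigma|\le\pi/2$.

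Thus the real numbers $\omega_{\sigma_1},\omega_{\sigma_2}$ are the same for both outchannels. The interval between them parametrizes an arc of the circle, from $e_{\sigma_1}$ to $e_{\sigma_2}$, which contains neither of the two points $e_\theta$. This contradicts the choice of $\sigma_1$ and $\sigma_2$.
\end{proof}

\subsection*{The trap}

\begin{claim}\label{trap}
Let $0<\alpha<\beta<1$ be regular angles, and put $x=z_\alpha$, $y=z_\beta$, $S=\varphi((\alpha,\beta)\times(0,\rho))$ and $Q=U\cap\partial S$. Let $W$ be a compact invariant set with $M\subseteq W\subseteq M\cup S$. Suppose that
\begin{equation}\label{hyp}
E_t\cap\ol Q=\emptyset\quad\text{whenever }b(t)\in\{\alpha,\beta\}\text{ and }\Phi_t\cap W\ne\emptyset.
\end{equation}
Let $\lambda\subseteq W\sm\{x,y\}$ be a continuum which meets $S$ or contains $\Pi_\sigma$ for some $\sigma\in(\alpha,\beta)$. Then
\begin{enumerate}
\item $x,y\notin f(\lambda)$;
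\item if $\operatorname{dist}(f^k(z),M)\to0$ uniformly on $\lambda$, then $\lambda\cap f(\lambda)=\emptyset$.
\end{enumerate}
\end{claim}
\begin{proof}
Take $\gamma$ as in \eqref{gamma} for the outchannel $0$, disjoint from all rays with angles in $[\alpha,\beta]$. Let $I_x$ and $I_y$ be straight segments from $x$ and $y$ to nearest points of $\gamma([0,n])$. Their lengths tend to $0$ as $n\to\infty$, so for large $n$ they end on $\gamma([1,n])$. Let $\Gamma$ be the closed path formed by $Q$, $I_y$, a part of $\gamma([1,n])$, and $I_x$. Let $\mathcal P$ be the set of points off $\Gamma$ about which $\Gamma$ has nonzero winding number. Note that $W$ misses both $Q$ and $\gamma$.

First we show that $\lambda\subseteq\mathcal P$ for large $n$. There is a ray $R_\sigma$, with $\alpha<\sigma<\beta$, which either meets $\lambda$ in $S$ or has its limit set in $\lambda$. In the first case keep only the part of the ray from $\infty$ to such a point of $\lambda$. In both cases its union with $\lambda$ is closed and connected and misses $x$ and $y$. For large $n$ this union meets $\Gamma$ only at the point where the ray crosses $Q$. So the winding number on $\lambda$ is $\pm1$.

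Next we show that, for large $n$,
\begin{equation}\label{out}
\text{if $z\in W$ and $f(z)\in\Gamma$, then $z\notin\ol{\mathcal P}$.}
\end{equation}
As $f(z)\in W$, it lies on one of the two segments, say $I_x$, and is not its endpoint on $\gamma$. Thus the segment $[x,f(z)]$ misses $\gamma([0,n])$. Lift it by $g$ to a path from $h(z)$ to some $z'_t$ with $b(t)=\alpha$. The $h$-preimage $B$ of this lift is a continuum containing $z$ and $\Phi_t$. For large $n$ it lies in any prescribed neighborhood of $\Phi_t$, uniformly in $z$, and there are only $d$ such fibers. Hence $\Phi_t$ meets $W$, and by \eqref{hyp} the set $B\cup L_t$ misses $\ol Q\cup I_x\cup I_y$. It also misses $\gamma([1,n])$, because its image $[x,f(z)]\cup R_\alpha$ misses $\gamma([0,n])$. Since $B\cup L_t$ is connected and unbounded, $z$ lies in the unbounded component of $\C\sm\Gamma$. This proves \eqref{out}, and (1) follows.

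Suppose now that $\lambda$ meets $f(\lambda)$. If $f^k(\lambda)\subseteq\mathcal P$, then $f^{k+1}(\lambda)$ misses $\Gamma$ by \eqref{out}. It is connected and meets $f^k(\lambda)$, so it lies in $\mathcal P$ too. Under the hypothesis of (2),
\[
\Lambda=\bigcap_{l\ge0}\ol{\bigcup_{k\ge l}f^k(\lambda)}
\]
is therefore an invariant continuum in $M\cap\ol{\mathcal P}$. By \eqref{min}, $Z\subseteq\ol{\mathcal P}$. But some $z\in Z$ has $f(z)=x$, which contradicts \eqref{out}.
\end{proof}

\subsection*{The order of the lifted rays}

Since $0$ is an outchannel, $L_0$ converges in $\hat U$ to the boundary point $0$. In particular $Z\subseteq\ol{L_0}$. Put $A_0=A\cap(0,d)$. For $t\in A_0$ let $K_t$ be the component of $E_t\cap U$ containing $L_t$. As $E_t$ is closed and connected and meets $M$, the closure of $K_t$ meets $Z$. So the set $P_t\subseteq\R/\Z$ of boundary points of $\hat U$ at which $K_t$ accumulates is nonempty and compact. (If $h$ is a homeomorphism, then $K_t=L_t$ and $P_t$ is the external angle of its landing point.)

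If $\theta\in P_t$, then $\Pi_\theta\subseteq\Phi_t$. Hence the sets $P_t$ are pairwise disjoint and do not contain $0$, and we regard them as subsets of $(0,1)$. For $s<t$ in $A_0$, the closures of $L_0$, $K_s$ and $K_t$ in $\hat U$ are continua from the center to the boundary, disjoint except at the center. They reach the boundary in the cyclic order in which they leave the center, so
\begin{equation}\label{order}
\max P_s<\min P_t\quad\text{for $s<t$ in $A_0$.}
\end{equation}
Let $V_t^+$ be the component of $U\sm(L_0\cup K_t)$ containing the rays $L_u$ with $t<u<d$. Let $V_t^-$ be the one containing those with $0<u<t$.

\begin{claim}\label{sides}
Let $t\in A_0$ and $0<s<t$.
\begin{enumerate}
\item If $J\subseteq(\max P_t,1)$ is compact, then $\varphi(J\times(0,\rho])\subseteq V_t^+$ for small $\rho$.
\item $L_s$ misses $V_t^+$. If $s$ is regular, then $E_s$ misses $V_t^+$ and contains no $z_\theta$ with regular $\theta\in(\max P_t,1)$.
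\end{enumerate}
The symmetric statements hold for $V_t^-$, the interval $(0,\min P_t)$, and $t<s<d$.
\end{claim}
\begin{proof}
For (1), enlarge $J$ to a compact interval whose interior contains $P_u$ for some $u>t$. For small $\rho$ the connected set $\varphi(J\times(0,\rho])$ misses $L_0\cup K_t$, and it meets $K_u\subseteq V_t^+$.

If (2) fails, there is a path from a point of $L_s$, or of $E_s$, to some $L_u$ with $t<u<d$, which lies in $V_t^+$ except possibly for its initial point. Add to it a closed unbounded subray of $L_u$, and either such a subray of $L_s$ or the set $E_s$. We obtain a closed connected set disjoint from $L_0\cup\ol{K_t}$. The latter set is connected, because $\ol{K_t}$ meets $Z\subseteq\ol{L_0}$. This contradicts Lemma \ref{sep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We look for a place where the angle $b(t)$ of $f(L_t)$ passes the position $P_t$ of $L_t$. The set $A_0$ accumulates at $0$, where $b(t)\to1$, and at $d$, where $b(t)\to0$. By \eqref{order} the numbers
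\[
t_0=\sup\{t\in A_0:b(t)>\max P_t\},\qquad t_1=\inf\big(A_0\cap(t_0,d)\big)
\]
are well defined and lie in $(0,d)$. Either $t_0=t_1$ is an interior point of $\ol A$, or $(t_0,t_1)$ is a gap. Just to the right of $t_1$ we have $b(t)\le\max P_t$, which is bounded away from $1$. So $t_1$ is not an integer, and by Claim \ref{gaps} neither is $t_0$.

Put $b_0=b(t_0)$ and $b_1=b(t_1)$. By \eqref{order} the sets $P_t$ converge to a point $\theta_0$ as $t\uparrow t_0$, and to a point $\theta_1$ as $t\downarrow t_1$. The definition of $t_0$, together with Claim \ref{gaps}(2), gives
\[
0<\theta_0\le b_0\le b_1\le\theta_1<1.
\]
By (R1) choose $s_n\uparrow t_0$ and $u_n\downarrow t_1$ in $A_0$, so that all limit points of the sets $\ol{L'_{s_n}}$ lie in $\ol{L'_{t_0}}$, and all limit points of the sets $\ol{L'_{u_n}}$ lie in $\ol{L'_{t_1}}$. For $t\in A_0$ write
\[
K_t^i=K_t\sm\psi(\{t\}\times[\rho_i,\infty)).
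\]
This set is connected and still accumulates on $P_t$.

\medskip
CASE I. Suppose $\theta_0=b_0$ or $b_1=\theta_1$. The two cases are symmetric, and we treat the first. Let $S_i$ be boxes at $-t_0$. For each $i$ and all large $n$, the set $K_{s_n}$ meets $Q_i$. Applying $f$ and letting $n\to\infty$, we see that $f(\ol{Q_i})$ meets $\ol{R_{b_0}}$. By (R3), $\Pi_{b_0}$ is invariant, so $\Pi_{b_0}=Z$ by \eqref{min}. By Claim \ref{gaps}(1), $t_0$ is not an endpoint of a gap, and so it is interior to $\ol A$.

Given large $i$ and any $j$, for large $n$ the connected set $K_{s_n}^i$ misses $\tilde Q_i$ and meets both $G(S_i)$ and $S_j$. Thus $t_0$ is a channel. By Claim \ref{unique} it is an inchannel.

Fix a large $i$. We apply Claim \ref{trap} with $S=S_i$ and $W=M\cup S_{i+1}\cup Q_{i+1}$. The set $W$ is compact and invariant, and $f^k(W)\subseteq M\cup S_{i+1+k}$ for $k\ge1$. The set $f(\ol{Q_i})$ lies in $M\cup S_{i+1}$ and misses $\ol{Q_i}$. So it misses $\ol{R_{\alpha_i}}\cup\ol{R_{\beta_i}}$, and \eqref{hyp} holds.

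Since $f$ is not constant on $Z$, there are $j,j'>i+1$ with $f(Q_j)\cap f(Q_{j'})=\emptyset$. For large $n$ the set $K_{s_n}$ meets both crosscuts. As $f$ is constant on $\Phi_{s_n}$, one of the intersection points, say $z$, lies on $L_{s_n}$. Then $z\in S_{i+1}$ and $f(z)\in U$, so $f(z)\in S_{i+2}$. An arc $\lambda\subseteq S_{i+1}$ from $z$ to $f(z)$ contradicts Claim \ref{trap}(2).

\medskip
CASE II. Suppose $\theta_0<b_0\le b_1<\theta_1$. Choose regular angles $\alpha\in(\theta_0,b_0)$ and $\beta\in(b_1,\theta_1)$, and put $x=z_\alpha$, $y=z_\beta$.

There are finitely many $t\in A_0$ with $b(t)\in\{\alpha,\beta\}$, and none lies in $[t_0,t_1]$. If $t<t_0$, apply Claim \ref{sides} to $V^+_{s_n}$ with $s_n>t$. If $t>t_1$, apply it to $V^-_{u_n}$ with $u_n<t$. We find that \eqref{hyp} holds for $W=M$ and small $\rho$. By Claim \ref{trap}(2) it now suffices to construct a continuum $\lambda\subseteq M\sm\{x,y\}$ which contains $\Pi_{b_0}$ and meets its image.

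Let $Y=Y(t_0,t_1)$, and split $g^{-1}(\{x,y\})$ into its part $F$ in $M'$ and its part $F'$ outside $M'$. We claim that
\begin{equation}\label{Y}
\Pi'_{t_0}\subseteq Y\cap M'\quad\text{and}\quad Y\cap F=\emptyset.
\end{equation}
If $t_0<t_1$, this is Claim \ref{gaps}. If $t_0=t_1$, then $Y=\Pi'_{t_0}\subseteq M'$ by (R2). In that case take boxes $S_i$ at $-t_0$. The set $G(Q_i)\cup K^i_{-\alpha_i}\cup K^i_{-\beta_i}$ is a connected subset of $\tilde Q_i\cap U$. It accumulates on $P_{-\beta_i}$ and $P_{-\alpha_i}$, which tend to the distinct points $\theta_0$ and $\theta_1$. So if $Q^*$ is the crosscut of a small box at $\theta_0$, then $\tilde Q_i$ meets $Q^*$ for all large $i$. Hence $\Pi_{b_0}\subseteq f(\ol{Q^*})$. As $Q^*$ is arbitrarily small, $g(Y)=\Pi_{b_0}$ is a single point. It differs from $x$ and $y$, since no two rays land together. This proves \eqref{Y}.

By \eqref{Y} the set $\Pi_{b_0}=g(\Pi'_{t_0})$ misses $x$ and $y$. Applying Claim \ref{trap}(1) to it, we obtain
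\begin{equation}\label{Pi}
h(\Pi_{b_0})\cap F=\emptyset.
\end{equation}

Next we join $h(\Pi_{b_0})$ to $Y$ in $X'\sm F$. The set
\[
H=h^{-1}(Y)\cup\bigcup_{t_0\le t\le t_1}L_t
\]
is closed and contains all limit points of the sets $E_{s_n}\cup E_{u_n}$. Let $V_n=V^+_{s_n}\cap V^-_{u_n}$. By Claim \ref{sides}, $V_n$ contains $\varphi(b_0,r)$ for small $r$, and it misses $L_t$, and $E_t$ when defined, for $t\in[0,s_n)\cup(u_n,d]$. In particular it misses a neighborhood of $L_0$, so its boundary in $U$ lies in $K_{s_n}\cup K_{u_n}$.

Consider the continua $J_r=\Pi_{b_0}\cup\varphi(\{b_0\}\times(0,r])$ for $r\ge0$, where $J_0=\Pi_{b_0}$. If $J_r$ misses $H$, then for all large $n$ it misses $E_{s_n}\cup E_{u_n}$, and so $J_r\cap U\subseteq V_n$. In that case $J_r\cap U$ misses every ray $L_t$, and every $\Phi_t$ with $t\in A_0\sm[t_0,t_1]$. Together with \eqref{Pi} this shows that
\[
J_r\cap H=\emptyset\quad\Longrightarrow\quad J_r\subseteq X\ \text{ and }\ h(J_r)\cap F=\emptyset.
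\]
Since $X$ is bounded, there is a least $r\geq0$ for which $J_r$ meets $H$. For this $r$ we still have $J_r\subseteq X$, so $J_r$ meets $H\cap X=h^{-1}(Y)$. If $r>0$, the endpoint $\varphi(b_0,r)$ lies in $h^{-1}(Y)$. By \eqref{Y} and \eqref{Pi}, $Y\cup h(J_r)$ is therefore a continuum in $X'\sm F$.

Choose $q\in\Pi_{b_0}$ and $p\in\Pi'_{t_0}$. The points $h(q)$ and $p$ lie in $Y\cup h(J_r)\subseteq X'\sm F$, and also in $M'\subseteq X'\sm F'$. By Lemma \ref{jan} they lie in a continuum $\lambda'\subseteq X'\sm g^{-1}(\{x,y\})$. As $g(p)\in\Pi_{b_0}$, the set $\lambda=g(\lambda')\cup\Pi_{b_0}$ is a continuum in $M\sm\{x,y\}$. It contains both $q$ and $f(q)$. This contradicts Claim \ref{trap}(2) and completes the proof.
\end{proof}

We deduce Theorem \ref{main2} by extending $f|_C$ to a branched covering. The tool is the known fact that a holomorphic function on a closed disk is a polynomial in a suitable coordinate (see \cite{Ri}), whose short proof we include.

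\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $N$ is an open disk. By Sto\"ilow's theorem \cite{Wh} and uniformization, $f=\phi\circ k$, where $k$ is a homeomorphism of $N$ onto the unit disk or the plane and $\phi$ is holomorphic and nonconstant. Choose closed round disks $\Delta$ and $\Delta_1$ with $k(C)\subseteq\operatorname{int}\Delta$, $\Delta\subseteq\operatorname{int}\Delta_1$ and $\Delta_1\subseteq k(N)$.

Correcting Taylor polynomials by Hermite interpolation at the critical points, we find a polynomial $p$ with $p-\phi=e\cdot(\phi')^2$, where $e$ is holomorphic and as small as we wish on $\Delta_1$. Write $\phi(z+v)=\phi(z)+v\phi'(z)+v^2R(z,v)$. By the implicit function theorem, the equation $u+u^2R(z,u\phi'(z))=e(z)$ has a small holomorphic solution $u(z)$ on $\Delta_1$. Then $\chi(z)=z+u(z)\phi'(z)$ satisfies $\phi\circ\chi=p$. Being close to the identity, $\chi$ is injective on $\Delta$, and $k(C)\subseteq\chi(\Delta)$.

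By the Schoenflies theorem, $\chi^{-1}\circ k$ extends from $k^{-1}(\chi(\Delta))$ to a homeomorphism $h$ of the plane. The branched covering $p\circ h$ agrees with $f$ on $C$, and Theorem \ref{main1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
Work in a connected neighborhood of $C$. An antiholomorphic map is either constant, or light and open. In case (2) the Jacobian does not change sign and point preimages are countable, so $f$ is light. Around any point $z$ there are arbitrarily small disks whose boundaries miss $f^{-1}(f(z))$. The degree of $f$ over $f(z)$ on such a disk is nonzero, since nearby regular values are attained and all their preimages count with the same sign. Hence $f$ is open, and Theorem \ref{main2} applies.
\end{proof}

\section{Examples}

We close with two elementary examples. The first shows that the fixed points given by Theorem \ref{main1}, unlike those of Theorem B, need not survive a perturbation.

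\begin{example}\label{index}
The orientation reversing homeomorphism
\[
f(x,y)=\big(x+\tfrac12\operatorname{dist}(x,[0,1]),\,-y\big)
\]
preserves $C=[0,1]\times[-1,1]$, and all its fixed points lie in $C$. For every $\varepsilon>0$ the homeomorphism $f+(\varepsilon,0)$ has no fixed point. Thus the fixed point index of $f$ around $C$ is zero.
\end{example}

\begin{example}
Acyclicity is needed in Theorem \ref{main2}, even when orientation is reversed. The map $z\mapsto-1/\bar z$ is antiholomorphic and injective near the unit circle, preserves that circle, and has no fixed point.
\end{example}

The last map sends the inner side of the circle to the outer side, so by \eqref{hull} it does not extend to an oriented map. For orientation reversing homeomorphisms of the whole plane, K.~Kuperberg \cite{Ku} proved that every continuum mapped onto itself contains a fixed point, whether or not it separates the plane. This suggests the following.

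\medskip\noindent
{\bfseries Question.} {\itshape Let $f$ be a negatively oriented map of the plane, and let $C$ be a plane separating continuum with $f(C)=C$. Must $f$ have a fixed point in $C$ itself, rather than just in $T(C)$?}

\begin{thebibliography}{99}

\bibitem{Ak} V. Akis, \emph{On the plane fixed point problem}, Topology Proc. \textbf{24} (1999), 15--31.

\bibitem{Be1} H. Bell, \emph{On fixed point properties of plane continua}, Trans. Amer. Math. Soc. \textbf{128} (1967), 539--548.

\bibitem{Be2} H. Bell, \emph{A fixed point theorem for plane homeomorphisms}, Fund. Math. \textbf{100} (1978), 119--128.

\bibitem{BFMOT} A. M. Blokh, R. J. Fokkink, J. C. Mayer, L. G. Oversteegen and E. D. Tymchatyn, \emph{Fixed point theorems for plane continua with applications}, Mem. Amer. Math. Soc. \textbf{224} (2013), no. 1053.

\bibitem{BO} A. Blokh and L. Oversteegen, \emph{A fixed point theorem for branched covering maps of the plane}, Fund. Math. \textbf{206} (2009), 77--111.

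\bibitem{Bo} J. P. Boro\'nski, \emph{On a generalization of the Cartwright--Littlewood fixed point theorem for planar homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 1815--1824.

\bibitem{By} S. M. Boyles, \emph{A counterexample to the bounded orbit conjecture}, Trans. Amer. Math. Soc. \textbf{266} (1981), 415--422.

\bibitem{Bd} F. E. Browder, \emph{On continuity of fixed points under deformations of continuous mappings}, Summa Brasil. Math. \textbf{4} (1960), 183--191.

\bibitem{Br} M. Brown, \emph{A short short proof of the Cartwright--Littlewood theorem}, Proc. Amer. Math. Soc. \textbf{65} (1977), 372.

\bibitem{CL} M. L. Cartwright and J. E. Littlewood, \emph{Some fixed point theorems}, Ann. of Math. (2) \textbf{54} (1951), 1--37.

\bibitem{GS} A. Garc\'ia Sassi, \emph{Fixed points for branched covering maps of the plane}, Fund. Math. \textbf{254} (2021), 1--14.

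\bibitem{Il} S. D. Iliadis, \emph{Location of continua on a plane and fixed points}, Vestnik Moskov. Univ. Ser. I Mat. Meh. \textbf{25} (1970), no. 4, 66--70.

\bibitem{Kc} P. Kucharski, \emph{On Cartwright--Littlewood fixed point theorem}, arXiv:2108.02454.

\bibitem{Ku} K. Kuperberg, \emph{Fixed points of orientation reversing homeomorphisms of the plane}, Proc. Amer. Math. Soc. \textbf{112} (1991), 223--229.

\bibitem{Ma} R. D. Mauldin (ed.), \emph{The Scottish Book}, 2nd ed., Birkh\"auser, 2015.

\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Ri} T. Richards, \emph{Conformal equivalence of analytic functions on compact sets}, arXiv:1505.02671.

\bibitem{Sb} L. C. Siebenmann, \emph{Approximating cellular maps by homeomorphisms}, Topology \textbf{11} (1972), 271--294.

\bibitem{Si} K. Sieklucki, \emph{On a class of plane acyclic continua with the fixed point property}, Fund. Math. \textbf{63} (1968), 257--278.

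\bibitem{Wh} G. T. Whyburn, \emph{Analytic Topology}, Amer. Math. Soc. Colloq. Publ. 28, 1942.

\bibitem{Yo} J. W. T. Youngs, \emph{Homeomorphic approximations to monotone mappings}, Duke Math. J. \textbf{15} (1948), 87--94.

\end{thebibliography}

\end{document}
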